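\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{problem}{Problem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\ball}{\mathbf{B}^d}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\iprod}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\dbm}{\operatorname{dist}_{\mathrm{BM}}}
\newcommand{\dgr}{\operatorname{dist}_{\mathrm{G}}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\title{John's Bound for the Banach--Mazur Distance Is Not Sharp}
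\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By John's theorem of 1948, the Banach--Mazur distance between two centrally symmetric convex bodies in $\Rd$ is at most $d$. Gluskin showed that the linear order is correct, which leaves the question of the constant.

We prove that the distance is at most $\left(\frac{2}{\pi}+o(1)\right)d$. We also prove that it is strictly less than $d$ for every $d\ge 2$, which confirms the conjecture of Jim\'enez and Nasz\'odi on the extremal Gr\"unbaum distance for all pairs of symmetric bodies.

The asymptotic bound comes from a new position of a convex body, obtained from two extremal ellipsoids of revolution, one for the body and one for its polar. Each yields a part of a decomposition of the identity, and the two parts are almost orthogonal. The constant $2/\pi$ is optimal among bounds obtained by choosing positions of the two bodies and rotating one of them at random.
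\end{abstract}

\maketitle

\section{Introduction}

Comparing a symmetric convex body $K\subset\Rd$ with the \emph{Euclidean ball} and comparing it with \emph{another symmetric body} are understood to different degrees. For the first task, John's theorem \cite{Jo48} gives the sharp ratio $\sqrt d$. For the second, passing through the ball gives the ratio $d$, and it is not clear how much is lost on the way. In this paper, we show that a constant factor is always lost.

Our starting point is the work of Ivanov, L\'angi, Nasz\'odi and Sagmeister \cite{ILNS25} on John's problem for \emph{ellipsoids of revolution}. They found that restricting the admissible ellipsoids leaves a decomposition of the identity on a subspace, the axis, while the ellipsoid behaves like a ball on the orthogonal complement. We use this to bring a body into L\"owner position on one part of the space and into John position on another, without destroying the mean width estimates of a third position.

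\subsection{The diameter of the Banach--Mazur compactum}

\begin{dfn}
The \emph{Banach--Mazur distance} $\dbm(K,L)$ of convex bodies $K,L\subset\Rd$ is the least $r>0$ such that
\begin{equation}\label{eq:chain}
K'\subset L\subset rK'+z
\end{equation}
for some affine image $K'$ of $K$ and some $z\in\Rd$. We write $D(d)$ for the maximum of $\dbm(K,L)$ over all pairs of centrally symmetric convex bodies in $\Rd$.
\end{dfn}

The maximum exists by compactness. For origin-symmetric bodies, it suffices to consider linear images and $z=0$. John's theorem gives $D(d)\le d$, Gluskin \cite{Gl81} proved that $D(d)\ge cd$ with a universal constant $c>0$, and Stromquist \cite{St81} showed that $D(2)=3/2$. We refer to \cite{TJ89, LS26} for the history. We are not aware of any upper bound better than $d$ for large $d$.

\begin{problem}[Asymptotic sharpness of John's bound]\label{prob:asym}
Is it true that $\limsup_{d\to\infty}D(d)/d=1$?
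\end{problem}

\subsection{The case of equality}

If negative $r$ is allowed in \eqref{eq:chain}, then the least possible $|r|$ is the \emph{Gr\"unbaum distance} $\dgr(K,L)$. It equals $\dbm(K,L)$ when one of the bodies is symmetric. Gordon, Litvak, Meyer and Pajor \cite{GLMP04} proved that $\dgr(K,L)\le d$ for all convex bodies, and equality holds for a simplex and a ball.

Jim\'enez and Nasz\'odi \cite{JN11} conjectured that equality forces one of the two bodies to be a simplex. They proved this when one of the bodies is smooth or strictly convex. Kobos settled the planar case \cite{Ko15} and obtained a stability version for smooth bodies \cite{Ko19}; see \cite{GK26} for a recent account. For symmetric bodies, the conjecture predicts a negative answer to our second problem.

\begin{problem}[Attainment of John's bound]\label{prob:exact}
Is there a dimension $d\ge2$ with $D(d)=d$?
\end{problem}

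\subsection{Results}

The answer to both problems is negative. Throughout, $C$ denotes a universal constant whose value may change from line to line.

\begin{thm}[Answer to Problem~\ref{prob:asym}]\label{thm:asym}
For every $d\ge 2$,
\[
D(d)\le \frac{2}{\pi}\,d+C\,d^{11/12}(\ln d)^{1/4}.
\]
\end{thm}

\begin{thm}[Answer to Problem~\ref{prob:exact}]\label{thm:exact}
If $d\ge2$, then $\dbm(K,L)<d$ for all centrally symmetric convex bodies $K,L\subset\Rd$.
\end{thm}

The \emph{asymmetry} $\sigma(K)$ of a convex body $K$ is the least $\sigma$ such that $-K$ is contained in a translate of $\sigma K$.

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item There is a universal constant $c<1$ such that $D(d)\le cd$ for all $d\ge2$.
\item For every $a<\pi/2$ and all sufficiently large $d$, any two convex bodies $K,L\subset\Rd$ with $\sigma(K)\sigma(L)\le a$ satisfy $\dgr(K,L)\le\dbm(K,L)<d$.
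\end{enumerate}
\end{cor}

The main step towards Theorem~\ref{thm:asym} concerns a single body. Write $\rad K$ for the largest norm of a point of $K$, and $w(K)$ for the Gaussian width of $K$.

\begin{thm}[A position between John's and L\"owner's]\label{thm:position}
Every origin-symmetric convex body in $\Rd$, $d\ge2$, has a linear image $K$ such that
\begin{equation}\label{eq:position}
\rad K\cdot w(K^\circ)+\rad K^\circ\cdot w(K)\le\sqrt{\frac2\pi}\,d+C\,d^{5/6}\sqrt{\ln d}.
\end{equation}
\end{thm}

It is known that the first summand in \eqref{eq:position} is at most $\sqrt{2/\pi}\,d$ in L\"owner position, and dually, that the second is at most $\sqrt{2/\pi}\,d$ in John position; see \cite{SS95}. The point of Theorem~\ref{thm:position} is that, up to a lower order term, the \emph{sum} obeys the same bound in one position. The constant cannot be improved; see Subsection~\ref{sec:tight}.

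Estimating distances by a random orthogonal map is a classical method \cite{BG81, DMT81, TJ89}. The idea of first adapting the Euclidean structure, by splitting the space or by combining several ellipsoids, goes back to Davis, Milman and Tomczak-Jaegermann \cite{DMT81} and to Bourgain and Milman \cite{BM86}. These arguments lose constant factors. What is new here is the two-step construction of Section~\ref{sec:position} and the count of its weights, which lose none.

In the proof of Theorem~\ref{thm:exact}, we use a first-order condition for the distance of the kind introduced by Ader \cite{Ad38} and developed by Grundbacher and Kobos \cite{GK26}. The last step is the elementary inequality behind the CHSH Bell inequality, which was used in \cite{ALPSW20} to separate the nuclear norm from the operator norm.

We do not determine the asymptotic behavior of $D(d)/d$, and we do not settle the conjecture of Jim\'enez and Nasz\'odi for general non-symmetric pairs.

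In Section~\ref{sec:first}, we derive the first-order condition for our ellipsoids of revolution. We prove Theorem~\ref{thm:position} in Section~\ref{sec:position} and Theorem~\ref{thm:asym} in Section~\ref{sec:rotation}. Section~\ref{sec:equality} contains the proofs of Theorem~\ref{thm:exact} and Corollary~\ref{cor:main}; the proof of the theorem is independent of the earlier sections.

\subsection{Notation}

From now on, \emph{symmetric} means origin-symmetric. We write $\ball$ for the Euclidean unit ball, $K^\circ$ for the polar of $K$, and $a\otimes b$ for the operator $x\mapsto\iprod{b}{x}a$. For self-adjoint operators, $A\preceq B$ means that $B-A$ is positive semi-definite. For a compact set $X\subset\Rd$ and a standard Gaussian vector $g$, set
\[
\rad X=\max_{x\in X}|x|,\qquad w(X)=\E\max_{x\in X}\iprod{g}{x}.
\]
We also put
\[
\kappa=\sqrt{2/\pi},\qquad \gamma_d=\E|g|,
\]
so that $\E|\iprod{g}{u}|=\kappa$ for every unit vector $u$, and $\sqrt{d-1}\le\gamma_d\le\sqrt d$. For symmetric convex bodies $K,L$ and an operator $T$, let
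\[
\norm{T}_{K\to L}=\max\left\{\iprod{Tx}{p}:\ x\in K,\ p\in L^\circ\right\}.
\]
Thus, $\dbm(K,L)\le\norm{T}_{K\to L}\norm{T^{-1}}_{L\to K}$ for every invertible $T$.

The width $w$ is additive under Minkowski addition. If $T$ is a contraction of Euclidean space, then
\begin{equation}\label{eq:contraction}
w(TX)\le w(X).
\end{equation}
Indeed, $w(TX)$ is a convex function of $T$, it equals $w(X)$ for orthogonal $T$, and every contraction is a convex combination of orthogonal maps.

\section{First-order necessary conditions}\label{sec:first}

In this section, we minimize the volume of an ellipsoid that contains a given body and a given ball. The solution is an ellipsoid of revolution whose axis is selected by the problem. First, we record the resulting partial decomposition of the identity. Then we use it to describe the polar body.

\subsection{An ellipsoid of revolution with a free axis}

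We use John's theorem \cite{Jo48} in the following form. If $\ball$ is the smallest volume ellipsoid containing a symmetric convex body $M$, then there are unit vectors $u_j\in M$ and weights $c_j>0$, finitely many, with $\sum_j c_j\,u_j\otimes u_j=\id$.

\begin{lem}\label{lem:john}
Let $K\subset\Rd$ be a symmetric convex body, and let $\rho>0$. There are a positive definite operator $A\preceq\id$, a finite (possibly empty) family of unit vectors $u_j$ with weights $c_j>0$, and a positive semi-definite operator $\Sigma$ such that
\begin{equation}\label{eq:contact}
AK\subset\rho\ball,\qquad \rho u_j\in AK\ \text{ for all } j,
\end{equation}
and
\begin{equation}\label{eq:decomp}
\sum_j c_j\,u_j\otimes u_j+\Sigma=\id,\qquad A\Sigma=\Sigma A=\Sigma.
\end{equation}
\end{lem}

\begin{proof}
Write the smallest volume ellipsoid containing $M=\conv(K\cup\rho\ball)$ as $\rho A^{-1}\ball$, with $A$ positive definite. Since it contains $\rho\ball$, we have $A\preceq\id$. Since it contains $K$, we have $AK\subset\rho\ball$.

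Apply John's theorem to $\rho^{-1}AM$. Each of the resulting unit vectors $u$ is an extreme point of $\ball$, and therefore it belongs to $\rho^{-1}AK$ or to $A\ball$. In the second case, $u=Ay$ with $|y|\le1=|Ay|$. As $0\prec A\preceq\id$, this forces $Ay=y$, and hence $Au=u$.

Let the $u_j$ be those vectors that belong to $\rho^{-1}AK$, and let $\Sigma$ be the sum of the remaining terms of John's decomposition. Then \eqref{eq:contact} and \eqref{eq:decomp} hold.
\end{proof}

\begin{rem}
Let $F$ be the range of $\id-A$. In the terminology of \cite{ILNS25}, $A$ is an $F$-operator, and $\rho A^{-1}\ball$ is an ellipsoid of revolution with axis $F$. By \eqref{eq:decomp}, the operator $\sum_jc_j\,u_j\otimes u_j$ restricts to the identity on $F$, as in their condition for a fixed axis. Here the ball $\rho\ball$ accounts for the remaining part $\Sigma$.
\end{rem}

\subsection{Containment for the polar body}

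Under the notation of Lemma~\ref{lem:john}, set
\[
s=\sum_j c_j=\tr(\id-\Sigma),\qquad Z=\frac1\rho\sum_j c_j\,[-u_j,u_j].
\]
Note that $0\preceq\Sigma\preceq\id$ and $0\le s\le d$.

\begin{lem}\label{lem:polar}
We have
\[
(AK)^\circ\subset Z+\Sigma K^\circ,\qquad w(Z)=\frac{\kappa s}{\rho},\qquad \rad Z\le\frac{\sqrt d}{\rho}.
\]
\end{lem}

\begin{proof}
Let $p\in(AK)^\circ$, that is, $Ap\in K^\circ$. By \eqref{eq:contact}, $|\iprod{u_j}{p}|\le1/\rho$ for all $j$. Hence, by \eqref{eq:decomp},
\[
p=\sum_j c_j\iprod{u_j}{p}u_j+\Sigma Ap\in Z+\Sigma K^\circ .
\]
The support function of $Z$ is $y\mapsto\rho^{-1}\sum_jc_j|\iprod{u_j}{y}|$. Its Gaussian mean is $\kappa s/\rho$. For a unit vector $y$, the Cauchy--Schwarz inequality bounds it by
\[
\frac1\rho\Big(\sum_j c_j\Big)^{1/2}\Big(\sum_j c_j\iprod{u_j}{y}^2\Big)^{1/2}\le\frac{\sqrt d}{\rho}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:position}}\label{sec:position}

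We start from a position in which both widths are small, and apply Lemma~\ref{lem:john} twice. The first application controls the radius of the body, and the second controls the radius of the polar.

\subsection{The initial position}

The following theorem combines results of Lewis \cite{Le79}, Figiel and Tomczak-Jaegermann \cite{FT79}, and Pisier; see \cite[Chapter~6]{AGM15}.

\begin{prp}[The $MM^*$-estimate]\label{prp:mm}
Every symmetric convex body in $\Rd$, $d\ge2$, has a linear image $K_0$ with $w(K_0)\,w(K_0^\circ)\le C_0^2\,d\ln d$, where $C_0$ is a universal constant.
\end{prp}

We fix
\begin{equation}\label{eq:parameters}
\lambda=C_0\sqrt{d\ln d},\qquad \rho=d^{1/3}.
\end{equation}
After a dilation, the body in Proposition~\ref{prp:mm} satisfies $w(K_0)\le\lambda$ and $w(K_0^\circ)\le\lambda$.

\subsection{Two ellipsoids of revolution}

We prove a more detailed statement, which is also what we need for Theorem~\ref{thm:asym}. It splits the body into a long part of small width and a short part whose width is known.

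\begin{prp}\label{prp:split}
Every symmetric convex body in $\Rd$, $d\ge2$, has a linear image $K$ with the following property. There are numbers $s,t\in[0,d]$ and symmetric compact convex sets $V,W$ such that $K\subset V+W$ and
\begin{align}
\rad K^\circ&\le\rho, & w(K^\circ)&\le\kappa s/\rho+\lambda;\label{eq:splitpolar}\\
\rad V&\le\rho, & w(V)&\le\lambda;\label{eq:splitV}\\
\rad W&\le\sqrt d/\rho, & w(W)&=\kappa t/\rho.\label{eq:splitW}
\end{align}
Moreover,
\begin{equation}\label{eq:count}
s+t\le d+d^{2/3}.
\end{equation}
\end{prp}

\begin{proof}
Let $K_0$ be as above. Apply Lemma~\ref{lem:john} to $K_0$, obtaining $A$, $\Sigma$, the vectors $u_j$ and the weights $c_j$. Set $K_1=AK_0$ and $s=\sum_jc_j$. The operators $A$ and $\Sigma$ are contractions. Thus, by \eqref{eq:contact}, \eqref{eq:contraction} and Lemma~\ref{lem:polar},
\begin{equation}\label{eq:stepone}
\rad K_1\le\rho,\qquad w(K_1)\le\lambda,\qquad w(K_1^\circ)\le\kappa s/\rho+\lambda.
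\end{equation}

Next, apply Lemma~\ref{lem:john} to $K_1^\circ$, with the same $\rho$. Denote the resulting objects by $A'$, $\Sigma'$, $u_i'$ and $c_i'$, and set $t=\sum_ic_i'$. Define $K$ by
\[
K^\circ=A'K_1^\circ .
\]
Then $K=(A')^{-1}K_1$ is a linear image of the original body. We have $\rad K^\circ\le\rho$ by \eqref{eq:contact}, and $w(K^\circ)\le w(K_1^\circ)$ by \eqref{eq:contraction}. This proves \eqref{eq:splitpolar}.

Lemma~\ref{lem:polar}, applied to $K_1^\circ$, gives $K\subset V+W$, where
\[
V=\Sigma'K_1,\qquad W=\frac1\rho\sum_i c_i'\,[-u_i',u_i'],
\]
and it also gives \eqref{eq:splitW}. As $\Sigma'$ is a contraction, \eqref{eq:splitV} follows from \eqref{eq:stepone}.

It remains to prove \eqref{eq:count}. Put
\[
P=\sum_jc_j\,u_j\otimes u_j=\id-\Sigma,\qquad P'=\sum_ic_i'\,u_i'\otimes u_i'=\id-\Sigma'.
\]
The trace of a product of two positive semi-definite operators is non-negative. Hence,
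\begin{equation}\label{eq:traces}
0\le\tr(\Sigma\Sigma')=d-s-t+\tr(PP').
\end{equation}
We show that $P$ and $P'$ are almost orthogonal. Write $B=(A')^{-1}$. We have $B\succeq\id$ and $B\Sigma'B=\Sigma'$, so
\[
BP'B=B^2-\Sigma'\succeq P'.
\]
By \eqref{eq:contact}, $\rho u_j\in K_1$ and $\rho Bu_i'\in K_1^\circ$. Therefore $|\iprod{u_j}{Bu_i'}|\le\rho^{-2}$ for all $i$ and $j$, and
\[
\tr(PP')\le\tr(PBP'B)=\sum_{i,j}c_jc_i'\iprod{u_j}{Bu_i'}^2\le\frac{st}{\rho^4}\le d^{2/3}.
\]
Together with \eqref{eq:traces}, this yields \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:position}]
Let $K$ be as in Proposition~\ref{prp:split}. From $K\subset V+W$, we obtain
\[
\rad K\le\rho\,(1+d^{-1/6}),\qquad w(K)\le\kappa t/\rho+\lambda .
\]
By \eqref{eq:splitpolar}, the left-hand side of \eqref{eq:position} is then at most
\[
(1+d^{-1/6})(\kappa s+\rho\lambda)+(\kappa t+\rho\lambda)\le\kappa(s+t)+d^{5/6}+3\rho\lambda .
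\]
The claim follows from \eqref{eq:parameters} and \eqref{eq:count}.
\end{proof}

\section{Random rotations}\label{sec:rotation}

Throughout this section, $U$ is distributed according to the Haar probability measure on the orthogonal group $O(d)$. For symmetric compact convex sets $X,Y\subset\Rd$, write
\[
m(X,Y)=\gamma_d\;\E\max_{x\in X,\ y\in Y}\iprod{Ux}{y}.
\]
Since $U^\top$ has the same distribution as $U$, we have $m(X,Y)=m(Y,X)$. Also, $m$ is monotone in each argument and subadditive under Minkowski addition.

\subsection{Chevet's inequality with a sharp leading term}

We use three standard facts; see \cite[\S43]{TJ89} for the first and \cite{AGM15} for the other two.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:chevet} \emph{Chevet's inequality for orthogonal maps.} We have
\[
m(X,Y)\le C\big(\rad X\cdot w(Y)+\rad Y\cdot w(X)\big).
\]
\item\label{f:sudakov} \emph{Sudakov's inequality.} For every $\delta>0$, there is a finite set $N\subset X$ such that $X\subset N+\delta\ball$ and $\delta\sqrt{\ln|N|}\le Cw(X)$.
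\item\label{f:levy} \emph{Concentration on the sphere.} If $f$ is $b$-Lipschitz and $\theta$ is uniformly distributed on the unit sphere, then $\E\, e^{\tau(f(\theta)-\E f(\theta))}\le e^{C\tau^2b^2/d}$ for all real $\tau$.
\end{enumerate}
The constant in \ref{f:chevet} is too large for our purpose. However, it can be moved onto one of the two terms.

\begin{lem}\label{lem:chevet}
For every $\varepsilon\in(0,1]$,
\[
m(X,Y)\le(1+C\varepsilon)\,\rad X\cdot w(Y)+\frac{C}{\varepsilon}\,\rad Y\cdot w(X).
\]
\end{lem}

\begin{proof}
We may assume that $R=\rad X>0$. Choose $N$ as in \ref{f:sudakov} with $\delta=\varepsilon R$. Since $X$ is symmetric and convex,
\[
X\subset N+X',\qquad\text{where } X'=2X\cap\varepsilon R\,\ball .
\]
By \ref{f:chevet},
\begin{equation}\label{eq:remainder}
m(X',Y)\le C\big(\varepsilon R\,w(Y)+2\rad Y\cdot w(X)\big).
\end{equation}

Let $h$ be the support function of $Y$. It is non-negative, positively homogeneous and $(\rad Y)$-Lipschitz. For $x\in N$, the variable $h(Ux)$ is distributed as $|x|\,h(\theta)$. Its mean is $|x|\,w(Y)/\gamma_d\le R\,w(Y)/\gamma_d$. By \ref{f:levy} and the usual bound for the maximum of $|N|$ sub-Gaussian variables,
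\[
\E\max_{x\in N}h(Ux)\le\frac{R\,w(Y)}{\gamma_d}+CR\rad Y\sqrt{\frac{\ln|N|}{d}}
\le\frac{R\,w(Y)}{\gamma_d}+\frac{C\rad Y\cdot w(X)}{\varepsilon\sqrt d}.
\]
Multiplying by $\gamma_d\le\sqrt d$ and adding \eqref{eq:remainder} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:asym}}

The theorem follows from an estimate for the average rotation.

\begin{prp}\label{prp:average}
Any two symmetric convex bodies in $\Rd$, $d\ge2$, have linear images $K$ and $L$ such that
\[
\E\norm{U}_{K\to L}+\E\norm{U^{-1}}_{L\to K}\le2\kappa\sqrt d+C\,d^{5/12}(\ln d)^{1/4}.
\]
\end{prp}

\begin{proof}
Put both bodies in the position of Proposition~\ref{prp:split}. Denote the corresponding numbers by $s_K,t_K$ and $s_L,t_L$, and let $K\subset V+W$ be the splitting of $K$. Then
\[
\gamma_d\,\E\norm{U}_{K\to L}=m(K,L^\circ)\le m(V,L^\circ)+m(L^\circ,W).
\]
We apply Lemma~\ref{lem:chevet} to each term, with the arguments in the order shown. By \eqref{eq:splitpolar} for $L$, and by \eqref{eq:splitV} and \eqref{eq:splitW} for $K$,
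\begin{align*}
m(V,L^\circ)&\le(1+C\varepsilon)(\kappa s_L+\rho\lambda)+\frac C\varepsilon\,\rho\lambda,\\
m(L^\circ,W)&\le(1+C\varepsilon)\,\kappa t_K+\frac C\varepsilon\cdot\frac{\sqrt d}{\rho}\left(\frac d\rho+\lambda\right).
\end{align*}
By \eqref{eq:parameters}, each of the quantities $\rho\lambda$, $d^{3/2}/\rho^2$ and $\sqrt d\,\lambda/\rho$ is at most $Cd^{5/6}\sqrt{\ln d}$. Since $s_L,t_K\le d$, we get
\[
\gamma_d\,\E\norm{U}_{K\to L}\le\kappa(s_L+t_K)+C\varepsilon d+\frac C\varepsilon\,d^{5/6}\sqrt{\ln d}.
\]
Take $\varepsilon=\min\{1,\ d^{-1/12}(\ln d)^{1/4}\}$. As $d^{-1/12}(\ln d)^{1/4}$ is bounded, this gives
\[
\gamma_d\,\E\norm{U}_{K\to L}\le\kappa(s_L+t_K)+C\,d^{11/12}(\ln d)^{1/4}.
\]
The map $U^{-1}$ is also Haar distributed. Exchanging the roles of $K$ and $L$, we obtain
\[
\gamma_d\,\E\norm{U^{-1}}_{L\to K}\le\kappa(s_K+t_L)+C\,d^{11/12}(\ln d)^{1/4}.
\]
Add the last two inequalities. By \eqref{eq:count}, we have $s_K+t_K+s_L+t_L\le2d+2d^{2/3}$. Dividing by $\gamma_d\ge\sqrt{d-1}$ proves the proposition.
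\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Let $K$ and $L$ be as in Proposition~\ref{prp:average}. Choose an orthogonal map $U$ for which the sum of the two norms is at most its expectation. By the inequality of arithmetic and geometric means,
\[
\dbm(K,L)\le\left(\frac{\norm{U}_{K\to L}+\norm{U^{-1}}_{L\to K}}{2}\right)^2
\le\left(\kappa\sqrt d+C\,d^{5/12}(\ln d)^{1/4}\right)^2 .
\]
Since $\kappa^2=2/\pi$, the theorem follows.
\end{proof}

\subsection{Tightness of the results}\label{sec:tight}

The leading terms in Theorem~\ref{thm:position} and Proposition~\ref{prp:average} are optimal, as the cross-polytope shows. Let $K=T\conv\{\pm e_1,\dots,\pm e_d\}$, where $T$ is any invertible operator. Then $\rad K=\max_i|Te_i|$, and
\[
w(K^\circ)=\E\sum_i\left|\iprod{T^{-1}g}{e_i}\right|=\kappa\sum_i\left|(T^{-1})^\top e_i\right|\ge\kappa\sum_i\frac1{|Te_i|}.
\]
Hence,
\begin{equation}\label{eq:cross}
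\rad K\cdot w(K^\circ)\ge\kappa d
\end{equation}
in every position.

Now let $K$ and $L$ both be linear images of the cross-polytope. Testing $U$ on a point of $K$ of largest norm gives $\E\norm{U}_{K\to L}\ge\rad K\cdot w(L^\circ)/\gamma_d$, and similarly for $U^{-1}$. By \eqref{eq:cross},
\[
\E\norm{U}_{K\to L}\cdot\E\norm{U^{-1}}_{L\to K}\ge\frac{\kappa^2d^2}{\gamma_d^2}\ge\frac2\pi\,d .
\]
So no choice of positions lowers the constant $2/\pi$ for the average rotation. This example says nothing about $D(d)$ itself, since the two bodies are at distance $1$.

\section{The case of equality}\label{sec:equality}

We now turn to Theorem~\ref{thm:exact}. Assuming that the distance equals $d$, we show that in a position of maximal volume, the points responsible for this value form a second decomposition of the identity. We then use this decomposition to increase the volume.

\subsection{Extremal pairs}

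Let $K$ and $L$ be symmetric convex bodies in $\Rd$, and consider the compact convex set of operators
\[
\mathcal S=\{S:\ SK\subset L\}.
\]
Replacing $K$ by a linear image, we assume throughout this section that $\id$ maximizes $|\det|$ on $\mathcal S$. We use John's theorem for a pair of bodies, due in the symmetric case to Lewis \cite{Le79} and V.~Milman \cite[Theorem~14.5]{TJ89}; see also \cite{GLMP04, ILNS25}. It provides $v_i\in K$, $p_i\in L^\circ$ and $\alpha_i>0$ such that
\begin{equation}\label{eq:twobody}
\iprod{p_i}{v_i}=1,\qquad \sum_i\alpha_i\,v_i\otimes p_i=\id,\qquad \sum_i\alpha_i=d .
\end{equation}
The vectors $p_i$ span $\Rd$. Applying one linear map to both $K$ and $L$ preserves \eqref{eq:twobody} and the maximality of $\id$. Thus, we may also assume that
\begin{equation}\label{eq:euclid}
\sum_i\alpha_i\,p_i\otimes p_i=\id .
\end{equation}
Define the compact set
\[
X=\left\{x\in L\cap K^\circ:\ |x|^2=d\right\}.
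\]

\begin{lem}\label{lem:extremal}
If $x\in L$ and $q\in K^\circ$, then $\iprod{q}{x}\le d$. If equality holds, then $q=x\in X$.
\end{lem}

\begin{proof}
By \eqref{eq:twobody},
\[
\iprod{q}{x}=\sum_i\alpha_i\iprod{p_i}{x}\iprod{q}{v_i}.
\]
Both factors in each term lie in $[-1,1]$, so the sum is at most $d$. In the case of equality, $\iprod{q}{v_i}=\iprod{p_i}{x}\in\{-1,1\}$ for every $i$. The transpose of the decomposition in \eqref{eq:twobody}, together with \eqref{eq:euclid}, then gives
\[
q=\sum_i\alpha_i\iprod{q}{v_i}p_i=\sum_i\alpha_i\iprod{p_i}{x}p_i=x .\qedhere
\]
\end{proof}

\subsection{A second decomposition of the identity}

\begin{lem}\label{lem:second}
If $\dbm(K,L)=d$, then there are $x_1,\dots,x_m\in X$ and weights $\beta_1,\dots,\beta_m>0$ such that
\[
\sum_j\beta_j=1,\qquad \sum_j\beta_j\,x_j\otimes x_j=\id .
\]
\end{lem}

\begin{proof}
Fix $S\in\mathcal S$. For small $\tau>0$, the operator $S_\tau=\id+\tau(S-\id)$ is invertible and belongs to $\mathcal S$. Since $\dbm(K,L)=d$, we have $\norm{S_\tau^{-1}}_{L\to K}\ge d$. Thus, there are $x_\tau\in L$ and $q_\tau\in K^\circ$ with
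\[
d\le\iprod{q_\tau}{S_\tau^{-1}x_\tau}=\iprod{q_\tau}{x_\tau}-\tau\iprod{q_\tau}{(S-\id)x_\tau}+O(\tau^2).
\]
By Lemma~\ref{lem:extremal}, $\iprod{q_\tau}{x_\tau}\le d$. Consequently, as $\tau\to0^+$,
\[
\iprod{q_\tau}{x_\tau}\to d\qquad\text{and}\qquad\iprod{q_\tau}{(S-\id)x_\tau}\le O(\tau).
\]
Pass to a convergent subsequence and apply Lemma~\ref{lem:extremal} to the limit. We obtain a point $x\in X$ with $\iprod{Sx}{x}\le d$.

Hence, the compact convex set $\mathcal E=\conv\{x\otimes x:\ x\in X\}$ is non-empty, and
\[
\max_{S\in\mathcal S}\ \min_{E\in\mathcal E}\ \tr(ES)\le d .
\]
By the minimax theorem, there is an operator $E=\sum_j\beta_j\,x_j\otimes x_j\in\mathcal E$, with $x_j\in X$ and positive weights summing to $1$, such that
\begin{equation}\label{eq:minimax}
\tr(ES)\le d\qquad\text{for all } S\in\mathcal S .
\end{equation}

We claim that $E\in\mathcal S$. Indeed, for $y\in K$, we have $|\iprod{x_j}{y}|\le1$ because $x_j\in K^\circ$. Since also $x_j\in L$, it follows that $Ey=\sum_j\beta_j\iprod{x_j}{y}x_j\in L$.

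Taking $S=E$ in \eqref{eq:minimax} gives $\tr(E^2)\le d$. On the other hand, $\tr E=d$ by the definition of $X$. Therefore,
\[
\tr\left((E-\id)^2\right)=\tr(E^2)-d\le0 .
\]
As $E$ is self-adjoint, we conclude that $E=\id$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:exact} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
By Lemma~\ref{lem:extremal}, $K\subset L\subset dK$. Assume that $\dbm(K,L)=d$, and take $x_j$ and $\beta_j$ from Lemma~\ref{lem:second}. The vectors $x_j$ span $\Rd$ and $d\ge2$, so we may assume that $x_1$ and $x_2$ are linearly independent. Set
\[
\beta=\min\{\beta_1,\beta_2\},\qquad S=\id+\beta\,(x_1\otimes x_2-x_2\otimes x_1).
\]

We show that $S\in\mathcal S$. Let $y\in K$ and $a_j=\iprod{x_j}{y}\in[-1,1]$. By Lemma~\ref{lem:second},
\[
Sy=(\beta_1a_1+\beta a_2)\,x_1+(\beta_2a_2-\beta a_1)\,x_2+\sum_{j\ge3}\beta_ja_j\,x_j .
\]
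Since $|a_1+a_2|+|a_2-a_1|=2\max\{|a_1|,|a_2|\}\le2$, the absolute values of the coefficients sum to at most
\[
(\beta_1-\beta)+(\beta_2-\beta)+2\beta+\sum_{j\ge3}\beta_j=1 .
\]
The points $x_j$ belong to the symmetric convex body $L$, and hence $Sy\in L$.

However,
\[
\det S=1+\beta^2\left(|x_1|^2|x_2|^2-\iprod{x_1}{x_2}^2\right)>1 .
\]
This contradicts the maximality of $\id$ in $\mathcal S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:asym}, $D(d)\le\frac23 d$ for all sufficiently large $d$. For each of the finitely many remaining dimensions $d\ge2$, the maximum defining $D(d)$ is attained, so $D(d)<d$ by Theorem~\ref{thm:exact}. This proves (1).

For (2), translate $K$ so that $-K\subset\sigma(K)K$. The symmetric body $K\cap(-K)$ satisfies
\[
K\cap(-K)\subset K\subset\sigma(K)\,\big(K\cap(-K)\big).
\]
Do the same for $L$. The multiplicative triangle inequality and Theorem~\ref{thm:asym} give
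\[
\dbm(K,L)\le\sigma(K)\,\sigma(L)\,D(d)\le\left(\frac{2a}{\pi}+o(1)\right)d,
\]
which is less than $d$ for large $d$.
\end{proof}

\end{document}
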